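\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\numberwithin{table}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\erfc}{erfc}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{The $2/\pi$ conjecture for linear threshold functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A linear threshold function is the sign of an affine function on $\{-1,1\}^n$. We prove that every such function has Fourier weight greater than $2/\pi$ on levels $0$ and $1$, as conjectured by Benjamini, Kalai, and Schramm. The inequality holds with a remainder term, which shows that the minimal weight in dimension $n$ exceeds $2/\pi$ by a quantity of exact order $1/n$. The proof uses a degree argument to move the weights away from the integer vectors of even sum, and a sum rule for the critical points of the characteristic function of a Rademacher sum.
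\end{abstract}

\maketitle

\section{Introduction}
A function $f\colon\{-1,1\}^n\to\{-1,1\}$ is called a \emph{linear threshold function} if
\[f(x)=\sgn(a_0+a_1x_1+\cdots+a_nx_n)\]
for an affine form that does not vanish on the cube. By a classical theorem of Chow \cite{Chow}, such a function is determined by its \emph{Chow parameters} $\widehat f(0):=\E f$ and $\widehat f(i):=\E(fx_i)$, $1\leq i\leq n$, where $x_1,\ldots,x_n$ are independent uniform signs. We are interested in how small the quantity
\[W(f):=\sum_{i=0}^n\widehat f(i)^2\]
can be. This is the squared norm of the orthogonal projection of $f$ onto the affine functions. For the majority function of an odd number $n$ of variables, Stirling's formula gives
\begin{equation}\label{eq:maj}
W(f)=\frac2\pi+\frac1{\pi n}+O(n^{-2}).
\end{equation}
Benjamini, Kalai, and Schramm \cite[Rem.~3.7]{BKS} conjectured that $W(f)\geq2/\pi$ for every linear threshold function; see also \cite{ODproblems} and \cite[Conj.~5.3]{ODbook}. Our main result confirms this.

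\begin{theorem}\label{thm:main}
If $f$ is a linear threshold function on $\{-1,1\}^n$, then
\[W(f)\geq\frac2\pi+10^{-5}\sum_{i=0}^n\widehat f(i)^4.\]
\end{theorem}

Majority need not be the minimizer in a fixed dimension (see \cite{Jain}). However, Theorem~\ref{thm:main}, the Cauchy--Schwarz inequality, and \eqref{eq:maj} show that it exhibits the correct rate of convergence.

\begin{corollary}\label{cor:rate}
Let $W_n$ be the minimum of $W(f)$ over the linear threshold functions on $\{-1,1\}^n$. There are absolute constants $c,C>0$ such that
\[\frac cn\leq W_n-\frac2\pi\leq\frac Cn.\]
\end{corollary}

Gotsman and Linial \cite{GL} proved that $W(f)\geq1/2$. De, Diakonikolas, and Servedio \cite{DDS} showed that $1/2$ can be replaced by a strictly larger constant, and Fang and Wang \cite{FW} recently obtained $W(f)\geq0.551$, which is the best bound we have found in the literature. To see where the difficulty lies, suppose that $f(x)=\sgn(a\cdot x)$ with $|a|=1$. Testing $f$ against its own linear form gives $\sqrt{W(f)}\geq\E|a\cdot x|$, and the right-hand side is at least $1/\sqrt2$ by Szarek's sharp Khintchine inequality \cite{Szarek}. It is smaller than $\sqrt{2/\pi}$ near infinitely many integer directions, among them $(1,\ldots,1)$ in every even dimension. Near such a direction, the missing weight comes from the way in which an arbitrarily small perturbation breaks the ties.

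We will therefore test $f$ against a different linear form. A change of weights is also used in one of the two proofs in \cite{DDS}, but we need one that is accurate enough to retain the sharp constant. It is convenient to adjoin a Gaussian coordinate. From now on $x=(x_0,x_1,\ldots,x_n)$, where $x_0$ is a standard Gaussian variable independent of the signs $x_1,\ldots,x_n$.

\begin{theorem}\label{thm:test}
Suppose that $a$ is in $\mathbb{R}^{n+1}$ and that $a_0>0$. Then there is a unit vector $u$ in $\mathbb{R}^{n+1}$ such that
\[\E\big(\sgn(a\cdot x)\,u\cdot x\big)\geq\sqrt{\frac2\pi}+10^{-4}\sum_{i=1}^nu_i^4.\]
\end{theorem}

As in Haagerup's work on the Khintchine inequality \cite{Haagerup}, we express $\E|u\cdot x|$ in terms of the characteristic function of $u\cdot x$. Any deficit with respect to $\sqrt{2/\pi}$ is caused by the positive lobes of this function away from the origin, and these are indexed by integer vectors $k$ of even sum. We obtain $u$ by pushing $a$ away from every $k$ whose lobe is too large. Since $k\cdot x$ is either $0$ or at least $2$ in modulus, this rarely changes the sign of the linear form. A degree argument allows us to make all the pushes at once, and a sum rule for the critical points of the characteristic function bounds their total cost.

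The paper is organized as follows. In Section~\ref{sec:lobes}, we deduce Theorem~\ref{thm:main} and Theorem~\ref{thm:test} from an estimate for a single lobe, Lemma~\ref{lem:key}. Section~\ref{sec:size} bounds the size of a lobe, and Section~\ref{sec:tails} bounds the cost of a push. These bounds are combined in Section~\ref{sec:key} to prove Lemma~\ref{lem:key}. The only numerical input consists of values and extrema of explicit functions of one variable.

\section{Lobes and a change of weights}\label{sec:lobes}
Given a unit vector $u=(u_0,\ldots,u_n)$, we set
\[A:=\Bigg(\sum_{i=1}^nu_i^4\Bigg)^{1/2}\qquad\text{and}\qquad B:=1+\frac{A^2-A^6}{6}\geq1.\]
The characteristic function of $u\cdot x$ and its negative logarithmic derivative are
\[\varphi(t):=e^{-u_0^2t^2/2}\prod_{i=1}^n\cos(u_it)\qquad\text{and}\qquad g(t):=u_0^2t+\sum_{i=1}^nu_i\tan(u_it).\]
We regard $k$ in $\mathbb{Z}^n$ as a vector in $\mathbb{R}^{n+1}$ with $k_0=0$ and define its \emph{lobe} as
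\[I_k:=\left\{t>0\,:\,|tu_i-\pi k_i|<\pi/2\ \text{ for }i=1,\ldots,n\right\}.\]
Let $\Lambda$ be the set of nonzero $k$ in $\mathbb{Z}^n$ of even sum. The set of $t>0$ with $\varphi(t)>0$ is the disjoint union of $I_0$ and the intervals $I_k$ with $k$ in $\Lambda$. For $k$ in $\Lambda$, set
\[L_k:=\int_{I_k}\frac{\varphi(t)}{t^2}\,dt\qquad\text{and}\qquad E_k:=\E\left((u\cdot x)_+\one_{\{k\cdot x<0\}}\right).\]
If $I_k$ is nonempty, then $g$ increases from $-\infty$ to $\infty$ on $I_k$. We let $t_k$ be its zero there and define
\[q_k:=\varphi(t_k),\qquad m_k:=\frac1{g'(t_k)},\qquad\omega_k:=A^{1/5}m_kt_k^{-9/5}.\]
If $I_k$ is empty, then we set $\omega_k:=0$. The following two lemmas are trivial when $A=0$. In their proofs we write $p_0:=0$ and $p_i:=u_i^2$ for $i\geq1$, so that $\sum_{i=0}^nu_i^2p_i=A^2$.

\begin{lemma}\label{lem:central}
For every unit vector $u$,
\[\frac\pi2\,\E|u\cdot x|\geq\sqrt{\frac\pi2}\left(1+\frac{A^2B}{12}\right)-\sum_{k\in\Lambda}L_k.\]
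\end{lemma}

\begin{proof}
The function $p\mapsto p^{-1}\log\cos(t\sqrt p)$ has negative Taylor coefficients and is therefore concave. By Jensen's inequality, $\varphi\leq\varphi_A$ on $I_0$, where $\varphi_A(t):=\cos(At)^{1/A^2}$ for $At<\pi/2$ and $\varphi_A(t):=0$ otherwise. Hence
\[\frac\pi2\,\E|u\cdot x|=\int_0^\infty\frac{1-\varphi(t)}{t^2}\,dt\geq\int_0^\infty\frac{1-\varphi_A(t)}{t^2}\,dt-\sum_{k\in\Lambda}L_k.\]
Set $\theta(y):=\arccos e^{-y^2/2}$. We integrate by parts and substitute $\varphi_A(t)=e^{-r^2/2}$ to get
\begin{equation}\label{eq:theta}
\int_0^\infty\frac{1-\varphi_A(t)}{t^2}\,dt=\int_0^\infty\frac{Ar}{\theta(Ar)}\,e^{-r^2/2}\,dr.
\end{equation}

We claim that $\sqrt{s/(e^s-1)}\leq T(s):=1-s/4+s^2/96+s^3/384$ for $s>0$. Since $T>0.3$ on $[0,\infty)$, this is clear for $s\geq3.9$. For $s\leq3.9$, we use that the Bernoulli series is enveloping:
\begin{align*}
\frac{s}{e^s-1}&\leq1-\frac s2+\frac{s^2}{12}-\frac{s^4}{720}+\frac{s^6}{30240}\\
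&=T(s)^2-s^4\left(\frac1{5120}+\frac s{18432}+\frac{s^2}{147456}-\frac{s^2}{30240}\right)\leq T(s)^2.
\end{align*}
As $\theta'(y)=y/\sqrt{e^{y^2}-1}$, it follows that $\theta(y)/y\leq1-\tau+\frac3{10}\tau^2+\frac9{14}\tau^3$ for $\tau:=y^2/12$. The inequality $1/\xi\geq2(1+\tau)-(1+\tau)^2\xi$, valid for $\xi>0$, now gives
\[\frac y{\theta(y)}\geq1+\tau+\frac7{10}\tau^2-\frac14\tau^3-\frac85\tau^4-\frac23\tau^5.\]
Consequently, \eqref{eq:theta} is at least
\[\sqrt{\frac\pi2}\left(1+\frac{A^2}{12}\left(1+\frac{7}{40}A^2-\frac{5}{192}A^4-\frac{7}{72}A^6-\frac{35}{1152}A^8\right)\right).\]
The inner parenthesis exceeds $B$ by at least $A^2\left(\frac1{120}-\frac5{192}A^2+\frac5{128}A^4\right)\geq0$.
\end{proof}

The next result is the sum rule. It allows us to distribute the gain of order $A^2$ in Lemma~\ref{lem:central} among the lobes.

\begin{lemma}\label{lem:sumrule}
For every unit vector $u$, we have $\sum_{k\in\Lambda}\omega_k\leq0.24A^2$.
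\end{lemma}

\begin{proof}
The function $g$ maps the upper half-plane into itself, and hence so does $-1/g$. The measure in the Herglotz representation of $-1/g$ (see \cite[Ch.~II]{Donoghue}) has mass $1$ at $0$ and mass $m_k$ at $\pm t_k$. For $y>0$, we therefore have
\[\frac1y+\sum_k\frac{2m_ky}{t_k^2+y^2}\leq\operatorname{Im}\frac{-1}{g(iy)}=\Bigg(u_0^2y+\sum_{j=1}^nu_j\tanh(u_jy)\Bigg)^{-1}\leq A\coth(Ay).\]
The final step is Jensen's inequality for $p\mapsto\tanh(y\sqrt p)/\sqrt p$, which is convex by its partial fraction expansion. Expanding $\coth$ in partial fractions, we get
\[\sum_k\frac{m_k}{t_k^2+y^2}\leq\sum_{j=1}^\infty\frac1{(\pi j/A)^2+y^2}.\]
Integration against $y^{-4/5}\,dy$ yields $\sum_km_kt_k^{-9/5}\leq\zeta(9/5)(A/\pi)^{9/5}$. It remains to note that $\zeta(9/5)\pi^{-9/5}=0.2397\ldots$.
\end{proof}

We can now state the main estimate, which says that it costs little to push away from a large lobe. Its proof occupies Sections~\ref{sec:size}--\ref{sec:key}.

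\begin{lemma}\label{lem:key}
Let $u$ be a unit vector and let $k$ be in $\Lambda$. If $L_k>0.35B\omega_k$, then $2\pi E_k\leq0.084B\omega_k$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
We may assume that $|a|=1$. Fix a positive integer $R$, and let $\Lambda_R$ be the finite set of $k$ in $\Lambda$ with $\|k\|_\infty\leq R$. The remaining lobes lie in $[\pi R,\infty)$, so they contribute at most $1/R$ to $\sum_kL_k$.

We regard $\chi_k:=(L_k-0.35B\omega_k)_+$ as a function of $u$ on the unit sphere. It is continuous. Indeed, $L_k$ is continuous everywhere, $\omega_k$ is continuous on the open set where $I_k\neq\emptyset$, and $0\leq\chi_k\leq L_k$, where $L_k$ vanishes off that set. If $I_k\neq\emptyset$ and $k_i\neq0$, then $k_iu_i>0$ and $I_k\subset(\pi/(2|u_i|),\infty)$. It follows that
\begin{equation}\label{eq:chi}
\chi_k(u)\leq L_k\leq k\cdot u\qquad\text{whenever }\chi_k(u)>0.
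\end{equation}

For $M>0$, consider the map
\[\Psi(u):=u+M\sum_{k\in\Lambda_R}\chi_k(u)\,k.\]
By \eqref{eq:chi}, we have $\Psi(u)\cdot u\geq1$. Thus $\Psi/|\Psi|$ is a self-map of the sphere that is homotopic to the identity, and so it is onto. We choose $u$ and $\lambda>0$ with $\Psi(u)=\lambda a$. The Gaussian coordinate of this equation reads $u_0=\lambda a_0$. Using \eqref{eq:chi} again, we find that
\[M\sum_{k\in\Lambda_R}\chi_k(u)^2\leq\Psi(u)\cdot u\leq\lambda\leq\frac1{a_0}.\]
By taking $M$ large, we can therefore ensure that $\sum_{k\in\Lambda_R}\chi_k(u)\leq1/R$.

If $u\cdot x>0>a\cdot x$, then the equation $\Psi(u)=\lambda a$ forces $k\cdot x<0$ for some $k$ with $\chi_k(u)>0$. By the symmetry of $x$, this implies that
\[\E\big(\sgn(a\cdot x)\,u\cdot x\big)=\E|u\cdot x|-4\E\left((u\cdot x)_+\one_{\{a\cdot x<0\}}\right)\geq\E|u\cdot x|-4\sum_{\chi_k(u)>0}E_k.\]
From Lemmas~\ref{lem:central}--\ref{lem:key}, we now obtain
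\[\frac\pi2\,\E\big(\sgn(a\cdot x)\,u\cdot x\big)\geq\sqrt{\frac\pi2}+\left(\frac{\sqrt{\pi/2}}{12}-0.434\cdot0.24\right)A^2B-\frac2R.\]
The constant in parentheses exceeds $2\cdot10^{-4}$. We let $R\to\infty$ and use the compactness of the sphere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Chow parameters of $f$ are the degree one coefficients of $\sgn(a_1x_1+\cdots+a_nx_n+a_0x_{n+1})$, so we may assume that $f$ is given by a linear form without constant term. We apply Theorem~\ref{thm:test} to $(\varepsilon,a_1,\ldots,a_n)$ and let $\varepsilon\to0^+$. Since the form does not vanish on the cube, we get a unit vector $u$ with
\[h\cdot u\geq\sqrt{2/\pi}+10^{-4}A^2,\qquad\text{where}\quad h:=\big(0,\widehat f(1),\ldots,\widehat f(n)\big).\]
For $d:=h-\sqrt{2/\pi}\,u$, this gives $W(f)-2/\pi\geq|d|^2+10^{-4}A^2$. In particular, $|d|\leq1$. Hence $\sum_ih_i^4\leq8|d|^2+4A^2$, and the result follows.
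\end{proof}

\section{The size of a lobe}\label{sec:size}
For the proof of Lemma~\ref{lem:key}, we fix $u$ and $k$ in $\Lambda$ with $I_k\neq\emptyset$, and we write $t$, $q$, $m$ for $t_k$, $q_k$, $m_k$. After changing signs, we may assume that $u_i\geq0$ and $k_i\geq0$ for every $i$. We also set
\[\theta_i:=tu_i,\qquad w_i:=\theta_i-\pi k_i,\qquad N:=\#\{i\,:\,k_i\neq0\}.\]
Thus $|w_i|<\pi/2$ for $i\geq1$, while $w_0=\theta_0$. We begin by showing that $L_k$ never exceeds its Laplace approximation by much.

\begin{lemma}\label{lem:laplace}
We have $L_k\leq1.24\sqrt{2\pi m}\,q/t^2$.
\end{lemma}

\begin{proof}
Set $\Phi(s):=-\log(\varphi(t+ts)/q)$ for $t+ts$ in $I_k$. Define $D_0:=\theta_0^2$ and $\xi_0:=0$, and for $i\geq1$ define $D_i:=\theta_i^2\sec^2\theta_i$ and $\xi_i:=\theta_i\tan\theta_i$. Note that $\xi_i^2\leq D_i$. We write
\[D:=\sum_{i=0}^nD_i=\frac{t^2}m\qquad\text{and}\qquad c:=\frac1D\sum_{i=0}^nD_i\xi_i.\]
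By the addition formula for the tangent and Jensen's inequality,
\[\frac{\Phi'(s)}s=\sum_{i=0}^n\frac{D_i}{C_i(s)-\xi_is}\geq\sum_{i=0}^n\frac{D_i}{1-\xi_is}\geq\frac D{1-cs}.\]
Here $C_0:=1$ and $C_i(s):=\theta_is\cot(\theta_is)\leq1$ for $i\geq1$, and all denominators are positive. Hence
\begin{equation}\label{eq:gamma}
\Phi(s)\geq-\frac D{c^2}\big(cs+\log(1-cs)\big),
\end{equation}
where the case $c=0$ is understood as a limit here and below.

We will use the elementary bounds
\begin{equation}\label{eq:elem}
\theta^2\sec^2\theta\geq8.8\qquad\text{and}\qquad2\theta\geq4.6\,|\sin2\theta|\qquad\text{for }\theta>\pi/2.
\end{equation}
Either two of the $k_i$ are nonzero, or some $k_i\geq2$. Since $(3\pi/2)^2>17.6$, we have in both cases that $\Phi''(s)\geq17.6(1+s)^{-2}$. In particular, $D\geq17.6$. With $\gamma:=1-2/17.6$, the function $(1-\gamma)\Phi(s)+2\log(1+s)$ is convex, and so it is at least $2s$. Combining this with \eqref{eq:gamma}, we get
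\[\frac{tL_k}q=\int\frac{e^{-\Phi(s)}}{(1+s)^2}\,ds\leq\int_{cs<1}(1-cs)^\nu e^{\nu cs-2s}\,ds=\frac{e^{\nu(1-y)}\Gamma(\nu+1)}{|c|\,(\nu(1-y))^{\nu+1}},\]
where $\nu:=\gamma D/c^2$ and $y:=2c/(\gamma D)$. We will see shortly that $y<1$. By Stirling's bound, the right-hand side is at most $e^\kappa\sqrt{2\pi/D}$, where
\[\kappa:=0.0604+\frac{c^2}{12\gamma D}-\log(1-y)-\nu\big(y+\log(1-y)\big).\]
Since $e^{0.214}<1.24$, it suffices to show that $\kappa\leq0.214$. Note that $\nu y^2/2=2/(\gamma D)$.

Suppose first that $c\leq0$. Since $c^2\leq D$, we have $-1<y\leq0$, whence
\[\kappa\leq0.0604+\frac{c^2/12-|c|+2}{\gamma D}\leq0.0604+\frac{\max(2,c^2/12)}{\gamma D}<0.19.\]

Suppose next that $c>0$. Set $\lambda:=D^{-1}\sum_{\xi_i>0}D_i$ and $\eta:=8.8/D$. The equation $g(t)=0$ implies that $\sum_{\xi_i>0}\xi_i\leq\sum_{\xi_i<0}|\xi_i|$. If $\xi_i<0$, then $\theta_i>\pi/2$, so $D_i\geq\max(8.8,4.6|\xi_i|)$ by \eqref{eq:elem}. It follows that $\eta\leq\min(\lambda,1-\lambda)$ and that
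\[c\leq\frac1D\sum_{\xi_i>0}(D_i-8.8)\xi_i\leq(\lambda-\eta)\max_i\xi_i\leq(\lambda-\eta)\min\left(\sqrt{\lambda D},\frac{(1-\lambda)D}{4.6}\right).\]
Thus $y\leq Y:=0.491(1-\lambda)(\lambda-\eta)<0.123$. In this range,
\[-y-\log(1-y)\leq\frac{y^2}2(1+0.75y)\leq0.55y^2.\]
Using also that $2/(\gamma D)\leq0.257\eta$ and $\eta Y\leq0.491/27$, we arrive at
\[\kappa\leq0.064+\left(0.095\lambda(\lambda-\eta)^2+Y+0.55Y^2+0.257\eta\right).\]
The expression in parentheses is convex in $\eta$, so we need only consider $\eta=0$, $\eta=\lambda\leq1/2$, and $\eta=1-\lambda\leq1/2$. The three resulting polynomials in $\lambda$ are bounded by $0.147$, $0.129$, and $0.15$, with maxima near $\lambda=0.59$, $0.5$, and $0.675$, respectively.
\end{proof}

A first consequence is that a large lobe must involve many coordinates when $A$ is small.

\begin{lemma}\label{lem:support}
Suppose that $L_k>0.35B\omega_k$.
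\begin{enumerate}
\item[(a)] If $A\leq1/\sqrt2$, then $N\geq2$.
\item[(b)] If $A\leq0.48$, then $N\geq4$.
\item[(c)] If $A\leq0.2$, then $N\geq24$ and $A\sqrt N\geq0.973$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\mu:=\sum_{k_i\neq0}u_i^2$. Then $A\sqrt N\geq\mu$ and $t^2\mu\geq\|k\|_1\pi^2/4$, so that $At\geq\pi\sqrt\mu/2$. Since $t^2(1-\mu)\leq|w|^2$ and $\|k\|_1\geq2$, we also have $1/\mu\leq1+|w|^2/4.9$. The hypothesis and Lemma~\ref{lem:laplace} give
\[\frac{q^2}m\geq\frac{0.35^2(At)^{2/5}}{2\pi\cdot1.24^2}\geq e^{-4.19}\mu^{1/5}.\]
For an upper bound, we may suppose that $|w_1|\geq|w_i|$ for $i\geq1$. We have
\[\frac{q^2}m=u_0^2q^2+e^{-w_0^2}\sum_{i=1}^nu_i^2\prod_{j\neq0,i}\cos^2w_j.\]
For $|s|<\pi/2$, we have $e^{s^2}\cos^2s\leq1$, $e^{2s^2}\cos^2s\leq2.36$, and $e^{s^2}\leq11.8$. Hence
\[\frac{q^2}m\leq e^{-|w|^2}\big(11.8u_1^2+2.36(1-u_1^2)\big)\leq e^{-|w|^2}(2.36+9.44A).\]
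Together, these estimates show that
\[|w|^2\leq4.19+\tfrac15\log(1+|w|^2/4.9)+\log(2.36+9.44A).\]
Thus $|w|^2\leq6.9$ in all cases, and $|w|^2\leq6.3$ if $A\leq0.48$.

Since $w=tu-\pi k$, we have $|w|^2\geq\pi^2(|k|^2-(k\cdot u)^2)\geq\pi^2|k|^2(1-\mu)$. If $N=1$, then $|k|^2\geq4$, so $A\geq\mu>0.8$. This proves (a). If $A\leq0.48$, then
\begin{equation}\label{eq:AN}
A\sqrt N\geq\mu\geq1-0.64/|k|^2.
\end{equation}
This excludes $N=2$, where $|k|^2\geq2$, and $N=3$, where $|k|^2\geq6$ by parity. Finally, if $A\leq0.2$, then \eqref{eq:AN} and $|k|^2\geq N\geq4$ give successively $N\geq18$, $N\geq24$, and $A\sqrt N\geq0.973$.
\end{proof}

\section{Tail estimates}\label{sec:tails}
We now estimate $E_k$. Fix the constants
\[\varrho:=0.537\qquad\text{and}\qquad\delta:=4\varrho-2=0.148.\]
Let $\sigma(s)$ denote the point of $[-\varrho,\varrho]$ closest to $s$, and define
\[H(s):=\exp\left(2\sigma(s)^2+4\varrho(|s|-\varrho)_+\right).\]
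Then $(\log H)'=4\sigma$ and $H(s)\geq\cosh2s$. This function encodes the splitting of a Rademacher sum into an $\ell^1$ part and an $\ell^2$ part, as in Montgomery-Smith's tail estimate \cite{MS}.

The exponential Chebyshev inequality is not quite sufficient for our purposes. We improve on it by the method of Eaton \cite{Eaton} and Pinelis \cite{Pinelis}. Let $\mathscr F$ be the class of $C^2$ functions $F$ on $\mathbb{R}$ such that $F(s)\geq s_+$, $F'\geq0$, and $F''$ is nonnegative, nondecreasing, and convex. For $F$ in $\mathscr F$, the function $p\mapsto F(s+\sqrt p)+F(s-\sqrt p)$ is convex. Applying Jensen's inequality in one coordinate at a time, we get Eaton's inequality
\begin{equation}\label{eq:eaton}
\E F(s+c\cdot x)\leq\E F(s+|c|x_0)
\end{equation}
for every real $s$ and every $c$ in $\mathbb{R}^{n+1}$.

\begin{lemma}\label{lem:envelope}
Set $y_0:=2\pi-1$. For every $v\geq0$ and $y\leq y_0$, there is an $F$ in $\mathscr F$ such that
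\[\E F(\sqrt v\,x_0-s)\leq\frac{0.459}{2e}\,e^{\delta(y_0-y)}e^{2v-2s}\qquad\text{for all }s\geq y.\]
\end{lemma}

\begin{proof}
Since $0.459e^{\delta y_0}>1$, we can take $F(s)=e^{2s}/(2e)$ if $y\leq0$. For $0\leq y\leq y_0$, we use $F_\beta(s):=\beta^2(s+2/\beta)_+^3/27$ with $\beta=2$ or $\beta=9/4$. The Fourier transform of $F_\beta(s)e^{-\beta s}$ has modulus $\frac{2e^2}{9\beta^2}(1+\xi^2/\beta^2)^{-2}$. By an exponential change of measure and Fourier inversion, we get for $s\geq y$ that
\[\E F_\beta(\sqrt v\,x_0-s)\leq\frac{e^2}{9\beta}J\Big(\frac{\beta^2v}4\Big)e^{\beta^2v/2-\beta s}\leq\frac{R_\beta(v,y)}{2e}e^{2v-2s},\]
where
\begin{align*}
J(v)&:=\frac1{2\pi}\int_{\mathbb{R}}\frac{e^{-v\xi^2/2}}{(1+\xi^2/4)^2}\,d\xi=\sqrt{\frac{2v}\pi}+\Big(\frac12-2v\Big)e^{2v}\erfc\sqrt{2v},\\
R_\beta(v,y)&:=\frac{2e^3}{9\beta}J\Big(\frac{\beta^2v}4\Big)e^{(\beta^2-4)v/2-(\beta-2)y}.
\end{align*}
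The function $J$ is decreasing and log-convex, with
\[J(0)=1/2,\qquad J(0.1)<0.446,\qquad J(2.88)<0.205,\qquad J(3.645)<0.187.\]
These values show that $R_{9/4}<1$ at $(0,0)$ and $(0.1,0)$, and that $R_{9/4}<0.459$ at $(0,y_0)$ and $(2.88,y_0)$. By log-convexity, $R_{9/4}\leq0.459e^{\delta(y_0-y)}$ in the trapezoid with these four vertices. Likewise, $R_2<1$ at $(0.1,0)$ and $R_2<0.459$ at $(2.88,y_0)$. Hence $R_2$ satisfies the same bound on the segment joining these two points, and therefore for all larger $v$.
\end{proof}

\begin{lemma}\label{lem:tail}
Fix $t'>0$ and set $w':=t'u-\pi k$. Then
\[E_k\leq\frac{P}{2e(e^{4\pi}-1)\,t'}\,e^{2w_0'^2}\prod_{i=1}^nH(w_i'),\]
where we may take $P=0.379$ or $P=1.327/\sqrt N$. We may also take $P=0.319$ if $N\geq2$ and $P=0.274$ if $N\geq4$.
\end{lemma}

\begin{proof}
Since $k\cdot x$ is an even integer and $t'u\cdot x=w'\cdot x+\pi k\cdot x$, we have
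\[t'E_k=\sum_{l=1}^\infty T_l,\qquad\text{where}\quad T_l:=\E\left((w'\cdot x-2\pi l)_+\one_{\{k\cdot x=-2l\}}\right).\]
With $\mathscr H:=e^{2w_0'^2}\prod_{i\geq1}H(w_i')$, our task is to show that $2eT_l\leq Pe^{-4\pi l}\mathscr H$.

We begin with $P=1.327/\sqrt N$, using Fourier inversion and H\"older's inequality as is customary in Littlewood--Offord theory (see \cite{Halasz}). The quantity
\[\frac{|\cosh(2s+i\theta)|^2}{H(s)^2}=\frac{\cosh^22s-\sin^2\theta}{H(s)^2}\]
is affine in $\sin^2\theta$. For $\sin^2\theta=0$, $1/2$, $1$, its supremum over $s$ is at most $1$, $0.694$, $0.58$, respectively. Comparing with the tangents to $e^{-p/2}$ at $p=0$ and $p=1$, we see that it is at most $e^{-(\sin^2\theta)/2}$. Hence
\begin{align*}
2e\,e^{4\pi l}T_l\leq\E\left(e^{2w'\cdot x}\one_{\{k\cdot x=-2l\}}\right)&\leq e^{2w_0'^2}\int_0^{2\pi}\prod_{j=1}^n|\cosh(2w_j'+ik_j\theta)|\,\frac{d\theta}{2\pi}\\
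&\leq\mathscr H\int_0^{2\pi}e^{-N(\sin^2\theta)/4}\,\frac{d\theta}{2\pi}.
\end{align*}
The last integral is $e^{-N/8}\mathrm I_0(N/8)$, where $\mathrm I_0$ is the modified Bessel function. The claim follows because $\max_{s>0}\sqrt se^{-s}\mathrm I_0(s)=0.4688\ldots$ (see \cite[Thm.~1]{BCV}).

For the other values of $P$, we choose a set $\mathcal R$ of $r\leq4$ indices with $k_i\neq0$. For $i$ in $\mathcal R$, write $w_i'x_i=|w_i'|\widetilde x_i$ with $\widetilde x_i=\pm x_i$. Let $Y:=\sum_{i\in\mathcal R}|w_i'|\widetilde x_i$ and
\[Z:=w_0'x_0+\sum_{i\notin\mathcal R\cup\{0\}}\sigma(w_i')x_i,\qquad M:=\sum_{i\notin\mathcal R\cup\{0\}}(|w_i'|-\varrho)_+,\]
so that $w'\cdot x\leq Y+Z+M$. Let $F$ be the function supplied by Lemma~\ref{lem:envelope} for
\[v:=\E Z^2\qquad\text{and}\qquad y:=y_0-M-\Big(\sum_{i\in\mathcal R}|w_i'|-1\Big)_+.\]

We fix the coordinates outside $\mathcal R$. The finite differences of $F$ of order at most four are nonnegative. Therefore $F(Y+Z+M-2\pi l)$ is a nonnegative combination of the indicators of the faces of $\{-1,1\}^{\mathcal R}$ that contain $\widetilde x=(1,\ldots,1)$. The set $\{k\cdot x=-2l\}$ contains no two adjacent vertices of this cube, so it contains at most half of each face of positive dimension. The set $\Omega:=\{\prod_{i\in\mathcal R}\widetilde x_i=1\}$ contains exactly half of each such face, and it contains $(1,\ldots,1)$. Consequently,
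\[T_l\leq\E\big(F(Y+Z+M-2\pi l)\one_\Omega\big).\]
Since $2\pi l-M-Y\geq y$, we may apply \eqref{eq:eaton} and Lemma~\ref{lem:envelope} conditionally on the coordinates in $\mathcal R$. This gives
\[2e\,e^{4\pi l}T_l\leq0.459\,e^{\delta(y_0-y)+2v+2M}\cdot\frac12\Bigg(\prod_{i\in\mathcal R}\cosh2w_i'+\prod_{i\in\mathcal R}\sinh2|w_i'|\Bigg).\]
We have $2+\delta=4\varrho$ and $(\sum_{\mathcal R}|w_i'|-1)_+\leq\sum_{\mathcal R}(|w_i'|-1/r)_+$. By the inequality of arithmetic and geometric means, the right-hand side is thus at most $0.459\,\Pi_r\mathscr H$, where
\[\Pi_r:=\sup_{s\geq0}\frac{\cosh^r2s+\sinh^r2s}{2H(s)^r}\,e^{\delta(rs-1)_+}.\]
For $r=1,2,4$, the numerator is $e^{2s}$, $\cosh4s$, $(\cosh8s+3)/4$, and the function under the supremum is nonincreasing for $s\geq\varrho$. The maxima are attained at $s=1/2$, $s\approx0.522$, and $s\approx0.479$, and they satisfy
\[\Pi_1<0.825,\qquad\Pi_2<0.694,\qquad\Pi_4<0.596.\qedhere\]
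\end{proof}

\section{Large lobes}\label{sec:key}
When all the $w_i$ are small, Lemma~\ref{lem:laplace} bounds $L_k$ by a multiple of $e^{-|w|^2/2}$, while Lemma~\ref{lem:tail} bounds $E_k$ by a multiple of $e^{2|w|^2}$. This suggests estimating the product $L_k^4E_k$. The remaining difficulty is that $m$ may be small when some $|w_i|$ is close to $\pi/2$. To deal with this, we set
\[\varepsilon(s):=\tan s-\sigma(s)\qquad\text{and}\qquad b:=0.707.\]

\begin{lemma}\label{lem:onevar}
If $|s|<\pi/2$, then $H(s)\cos^4s\leq(1+b\,\varepsilon(s)^2)^{-3/2}$.
\end{lemma}

\begin{proof}
The even function $G:=-\frac23\log(H\cos^4)-\log(1+b\varepsilon^2)$ vanishes at $0$, and
\[G'=\frac{2\varepsilon}{3(1+b\varepsilon^2)}\left(4+4b\varepsilon^2-3b\varepsilon'\right).\]
On $(0,\varrho)$ we have $\varepsilon'=\tan^2s<1$, so $G'>0$. On $(\varrho,\pi/2)$ we have $\varepsilon'=1+(\varepsilon+\varrho)^2$, so $G'$ has the sign of $\varepsilon^2-6\varrho\varepsilon+4/b-3-3\varrho^2$. The only local minimum of $G$ in $(0,\pi/2)$ therefore corresponds to the larger root $\varepsilon=2.50694\ldots$, where $s=1.25338\ldots$. At this point, $G=1.6947\ldots-1.6943\ldots>0$.
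\end{proof}

We write $\sigma_0:=w_0$, and $\sigma_i:=\sigma(w_i)$ and $\varepsilon_i:=\varepsilon(w_i)$ for $i\geq1$. The equation $g(t)=0$ then takes the form
\begin{equation}\label{eq:z}
z:=\sum_{i=0}^nu_i\sigma_i=-\sum_{i=1}^nu_i\varepsilon_i.
\end{equation}
Thus a large $u_i\varepsilon_i$ must be balanced by other coordinates or by $z$. The next lemma makes this quantitative in terms of
\[V:=\frac1{m\Delta},\qquad\text{where}\quad\Delta^2:=e^{bz^2}\prod_{i=1}^n(1+b\varepsilon_i^2).\]

\begin{lemma}\label{lem:V}
We have
\begin{equation}\label{eq:V1}
V\leq1.3514+\sqrt{0.004+0.816\min(A^2,1/2)}.
\end{equation}
If $A<1/2$, then also
\begin{equation}\label{eq:V2}
V^2\leq\max\big(1.66,\,8.003A(1-A)\big)+\frac{1.632A^2}{1-\sqrt{A/(1-A)}}.
\end{equation}
\end{lemma}

\begin{proof}
Summing over the indices with $\pm\varepsilon_i>0$, we define
\[r_\pm^2:=\sum\varepsilon_i^2,\qquad z_\pm:=\sum u_i|\varepsilon_i|,\qquad Q_\pm:=\sum u_i^2\varepsilon_i^2\leq z_\pm^2.\]
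Set $r^2:=r_+^2+r_-^2$ and $Q:=Q_++Q_-\leq Ar^2$. Then $z=z_--z_+$ by \eqref{eq:z}, and
\begin{align}
\frac1m&=1+\sum_{i=1}^nu_i^2(\sigma_i+\varepsilon_i)^2\leq1+\varrho^2+2\varrho\min\big(Ar,\sqrt Q\big)+Q,\label{eq:num}\\
\Delta^2&\geq1+b(r^2+z^2)+b^2(r_+^2r_-^2+r^2z^2).\label{eq:den}
\end{align}

We begin with \eqref{eq:V1}. The Cauchy--Schwarz inequality gives $r\geq z_++z_-$ and $r_+r_-\geq2z_+z_-$. Hence
\[r^2+z^2\geq2(z_+^2+z_-^2)\geq2Q\qquad\text{and}\qquad r_+^2r_-^2+r^2z^2\geq(z_+^2+z_-^2)^2\geq Q^2.\]
We can thus write $b(r^2+z^2)=s_1^2+s_2^2$ and $bQ=s_1s_2$ with $s_1,s_2\geq0$, and then $\Delta^2\geq(1+s_1^2)(1+s_2^2)$. By \eqref{eq:num},
\[\frac1m\leq1+\varrho^2+c_1s_1+c_2s_2+\frac{s_1s_2}b\]
for some $c_1,c_2\geq0$ with $c_1^2+c_2^2=4\varrho^2\min(A^2,1/2)/b$. The right-hand side is a bilinear form in $(1,s_1)$ and $(1,s_2)$. Computing its norm, we get
\[2V\leq\sqrt{(1+\varrho^2+1/b)^2+(c_1-c_2)^2}+\sqrt{(1+\varrho^2-1/b)^2+(c_1+c_2)^2}.\]
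The sum of the two radicands is fixed, and the first is always the larger. The maximum therefore occurs for $c_1=c_2$, which yields \eqref{eq:V1}.

Suppose now that $A<1/2$, and set $\alpha:=2\sqrt{A(1-A)}$. By symmetry, we may assume that $Q_+\geq Q_-$. We claim that
\begin{equation}\label{eq:balance}
Q\leq z^2+2\sqrt{Q_+}\,z_-\leq z^2+\alpha r_+r_-.
\end{equation}
The first inequality is clear if $\sqrt{Q_+}\leq z_-$. Otherwise, it follows from $Q_-\leq z_-^2$ and $0<\sqrt{Q_+}-z_-\leq|z|$. For the second, let $p\leq A$ be the largest $u_i^2$ with $\varepsilon_i>0$, and note that $Q_+\leq pr_+^2$ and $z_-^2\leq(1-p)r_-^2$.

By \eqref{eq:balance}, we have $\alpha^2r_+^2r_-^2\geq Q^2-2Qz^2$. Since also $\alpha^2r^2\geq2Q$, it follows from \eqref{eq:den} that
\[\Delta^2\geq1+br^2+\frac{b^2Q^2}{\alpha^2}\geq\left(1+\frac{bQ}\alpha\right)^2+b\left(1-\frac{2A}\alpha\right)r^2.\]
On the other hand, \eqref{eq:num} gives $1/m\leq\max(1+\varrho^2,\alpha/b)(1+bQ/\alpha)+2\varrho Ar$. We obtain \eqref{eq:V2} from the Cauchy--Schwarz inequality.
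\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
We will apply Lemma~\ref{lem:tail} with $t':=t-z$. We have
\[tt'=\sum_{i=0}^n\theta_i(\theta_i-\sigma_i)\geq\frac\pi2\left(\frac\pi2+\varrho\right)\|k\|_1\geq3.31\|k\|_1,\]
as is seen term by term from the fact that $s-\sigma(s)$ is nondecreasing. Thus $t'>0$. Since $z^2=(t-t')^2\geq tt'\log^2(t/t')$, we also have
\[\frac t{t'}\leq\exp\frac{|z|}{\sqrt{3.31\|k\|_1}}.\]
The function $\sigma$ is $1$-Lipschitz and $w'=w-zu$, so Taylor's formula and \eqref{eq:z} give
\[2w_0'^2+\sum_{i=1}^n\log H(w_i')\leq2w_0^2+\sum_{i=1}^n\log H(w_i)-2z^2.\]
Combining these estimates with Lemma~\ref{lem:onevar}, we find that
\[\frac t{t'}\,\frac{q^4}{m^3}\,e^{2w_0'^2}\prod_{i=1}^nH(w_i')\leq V^3\exp\Bigg(\frac{|z|}{\sqrt{3.31\|k\|_1}}-\Big(2-\frac{3b}2\Big)z^2\Bigg)\leq V^3e^{0.081/\|k\|_1}.\]
Since $\omega_k^5=Am^5/t^9$, Lemma~\ref{lem:laplace} and Lemma~\ref{lem:tail} now yield
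\begin{equation}\label{eq:product}
2\pi L_k^4E_k\leq\frac{(2\pi)^3\,1.24^4}{2e(e^{4\pi}-1)}\,X\,(B\omega_k)^5,\qquad\text{where}\quad X:=\frac{PV^3e^{0.081/\|k\|_1}}{AB^5}.
\end{equation}
The numerical factor in \eqref{eq:product} is less than $3.762\cdot10^{-4}$, and
\[\frac{3.762\cdot10^{-4}\cdot3.35}{0.35^4}<0.084.\]
In view of the hypothesis $L_k>0.35B\omega_k$, it therefore suffices to prove that $X\leq3.35$. We use Lemma~\ref{lem:support} to choose $P$, and we recall that $\|k\|_1\geq\max(2,N)$.

If $A\leq0.2$, then $N\geq24$, and we take $P=1.327/\sqrt N\leq1.364A$. By \eqref{eq:V2}, we have $V^3\leq2.396$. Hence $X\leq3.29$.

If $A\geq1/\sqrt2$, then we take $P=0.379$, and $V^3\leq7.92$ by \eqref{eq:V1}. The function $AB^5$ is log-concave in $A^2$, so its values at the endpoints show that $AB^5\geq0.957$. Hence $X\leq3.27$.

The remaining range is covered by the four intervals in Table~\ref{tab:X}. In the first two, we replace the maximum in \eqref{eq:V2} by the constants $1.681$ and $1.866$, respectively. In all four, the resulting upper bound for $V^3/A$ is a log-convex function of $\log A$, so it suffices to evaluate it at the endpoints. The function $B$ is increasing in this range, and we bound it by its value at the left endpoint. In each case $X\leq3.35$.
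\end{proof}

\begin{table}[ht]
\begin{tabular}{c|c|c|c|c|c|c}
$A$ & $N\geq$ & $P$ & Bound & $V^3/A\leq$ & $B^5\geq$ & $X\leq$\\
\hline
$[0.2,0.3]$ & $4$ & $0.274$ & \eqref{eq:V2} & $12.20$ & $1.033$ & $3.31$\\
$[0.3,0.37]$ & $4$ & $0.274$ & \eqref{eq:V2} & $12.82$ & $1.076$ & $3.34$\\
$[0.37,0.48]$ & $4$ & $0.274$ & \eqref{eq:V1} & $13.09$ & $1.117$ & $3.28$\\
$[0.48,1/\sqrt2]$ & $2$ & $0.319$ & \eqref{eq:V1} & $11.95$ & $1.195$ & $3.33$
\end{tabular}
\medskip
\caption{Estimates for the quantity $X$ in \eqref{eq:product}.}
\label{tab:X}
\end{table}

We have made no attempt to optimize the constant $10^{-5}$ in Theorem~\ref{thm:main}, and we do not know the precise asymptotics in Corollary~\ref{cor:rate}. Consider the majority function of an even number $j$ of variables, with ties broken by the majority $f_l$ of an odd number $l$ of further variables. This is a linear threshold function $f$ with
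\[W(f)=4^{-j}\binom j{j/2}^2\big(j+W(f_l)\big).\]
Letting $l\to\infty$ with $l=o(j)$, we find that
\[\limsup_{n\to\infty}\,n\left(W_n-\frac2\pi\right)\leq\frac{4-\pi}{\pi^2},\]
which is smaller than the coefficient $1/\pi$ in \eqref{eq:maj}.

\begin{question}
Does $n(W_n-2/\pi)$ converge to $(4-\pi)/\pi^2$?
\end{question}

\end{document}
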